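\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Ad{{\mathbb A}}
\def\G{{\mathbf G}}
\def\fa{{\mathfrak a}}
\def\Sg{{\mathfrak S}}
\def\F{{\mathcal F}}
\def\V{{\mathcal V}}
\def\SL{\mathrm{SL}}
\def\hgt{\mathrm{ht}}
\def\vol{\mathrm{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Quantum unique ergodicity for Eisenstein series on split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=\G(\Z)\backslash\G(\R)$, where $\G$ is a simply connected simple Chevalley group of rank $r\ge2$, such as $\SL_n$, $\mathrm{Sp}_{2n}$ or $E_8$. Let $E(\cdot,i\nu)$ be the unitary Eisenstein series of the Borel subgroup. We prove that as the distance from $\nu$ to the root hyperplanes tends to infinity,
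$$
\V(\nu)^{-1}|E(x,i\nu)|^2dx
$$
converges to the Haar probability measure on $X$. Here $\V(\nu)\asymp(\log|\nu|)^r$ is the volume of an explicit polytope. The same method shows that tempered Hecke cusp forms on any of these groups have no escape of mass, and gives quantum unique ergodicity for them under the same condition on $\nu$. The main result extends theorems of Luo--Sarnak and Jakobson from $\SL_2$ to all split simple groups.
\end{abstract}

\section{Introduction}
Let $Y$ be a locally symmetric space of finite volume. The Quantum Unique Ergodicity problem (\cite{RS}, and \cite{SV2} in higher rank) asks whether the mass of the eigenfunctions of $Y$ equidistributes in the high energy limit. When $Y$ is not compact it has continuous spectrum, and the question applies to Eisenstein series as well as to cusp forms. For the modular surface, Luo and Sarnak \cite{LS} showed that
$$
\frac1{\log t}\int_Yf(y)\,|E(y,\tfrac12+it)|^2dy\longrightarrow\frac6\pi\int_Yf(y)\,dy
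$$
(in the usual normalization of $E$), and Jakobson \cite{Ja} proved the corresponding statement in phase space. There are analogues for $\SL_2$ over number fields \cite{Ko,Tr,KL}, and Zhang \cite{Zh} treated the degenerate Eisenstein series on $\SL_n$ induced from the constant function on the $(n-1,1)$ parabolic. These proofs unfold the integral of $|E|^2$ against an automorphic form and express it through $L$-functions. For the Borel Eisenstein series no such expression is known, already on $\SL_3$. Zhang singles out the non-degenerate series as a much harder problem, related to shifted convolution sums in higher rank.

For cusp forms there is a different approach, due to Lindenstrauss \cite{Lin1}. One lifts a limit measure to a measure invariant under a diagonal group, proves positive entropy using Hecke operators, and applies measure rigidity. Positive entropy was proved by Bourgain and Lindenstrauss \cite{BrL} for surfaces and by Silberman and Venkatesh \cite{SV} in higher rank. Brooks and Lindenstrauss \cite{BL} for surfaces, and Shem-Tov \cite{ST} for $\SL_n$, showed that one place suffices for this step. Two further problems then remain. The limit may charge closed orbits of reductive subgroups, which is why $n$ is prime in the equidistribution theorems of \cite{SV,ST}. Also, mass may escape to the cusp. Escape was ruled out by Soundararajan \cite{Sound} on the modular surface and by de Faveri and Shem-Tov \cite{dFST} on a hyperbolic $4$-manifold, and is left open in \cite{ST}.

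In this paper we solve both problems for automorphic forms that are tempered at the finite places, without assuming that they are square integrable. This makes the ergodic method applicable to Eisenstein series.

Let $\G$ be a simply connected simple Chevalley group over $\Z$ of rank $r\ge2$, with Borel subgroup $\mathbf B=\mathbf T\mathbf N$. Put $G=\G(\R)=NAK$, $\Gamma=\G(\Z)$, $X=\Gamma\backslash G$ and $M=\mathbf T(\Z)$. Let $H:G\to\fa=\mathrm{Lie}\,A$ be given by $H(nak)=\log a$. Let $\F$ be the space of $K$-finite functions on $M\backslash K$, with the inner product given by the invariant probability measure. For $u\in\F$ and $\lambda\in\fa^*_{\mathbb C}$ put $u_\lambda(nak)=e^{(\lambda+\rho)(\log a)}u(k)$, and let $E(g,u,\lambda)$ be the meromorphic continuation of
$$
\sum_{\gamma\in\mathbf B(\Z)\backslash\Gamma}u_\lambda(\gamma g).
$$
The spherical series is $E(g,\lambda)=E(g,1,\lambda)$. We say that $\nu\in\fa^*$ \emph{tends to infinity regularly} if $|\nu(\alpha^\vee)|\to\infty$ for every root $\alpha$. The rates of growth may be unrelated. Some condition of this kind is needed, since $E(g,i\nu)$ vanishes identically when $\nu$ lies on a root hyperplane. Define
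$$
\V(\nu)=\sum_F|\det F^\vee|\prod_{\alpha\in F}\log|\nu(\alpha^\vee)|,
$$
where $F$ runs over the sets of $r$ positive roots, and $\det F^\vee$ is the determinant of their coroots in the basis of simple coroots. Finally let $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, and let $d_1,\dots,d_r$ be the degrees of the Weyl group. Our main theorem is as follows.

\begin{thm}\label{main}
Let $u,u'\in\F$ and $f\in C_c(X)$. As $\nu$ tends to infinity regularly,
$$
\frac1{\V(\nu)}\int_Xf(x)\,E(x,u,i\nu)\overline{E(x,u',i\nu)}\,dx\longrightarrow
\frac{\langle u,u'\rangle}{\xi(d_1)\cdots\xi(d_r)}\int_Xf(x)\,dx .
$$
\end{thm}

For $\SL_2$ the constant would be $1/\xi(2)=6/\pi$. For $\SL_n$ the sets $F$ that contribute are the spanning trees of the complete graph, and we obtain the following.

\begin{cor}
Let $Y=\SL_n(\Z)\backslash\SL_n(\R)/\mathrm{SO}(n)$ with $n\ge3$, and let $\Omega\subset Y$ be a compact set of positive volume whose boundary has volume zero. If $\nu=(t_1,\dots,t_n)$ and $\min_{j\ne k}|t_j-t_k|\to\infty$, then
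$$
\frac1{\vol(\Omega)}\int_\Omega|E(y,i\nu)|^2dy\sim\frac1{\xi(2)\cdots\xi(n)}\sum_{\mathcal T}\prod_{\{j,k\}\in\mathcal T}\log|t_j-t_k|,
$$
where $\mathcal T$ runs over the trees with vertex set $\{1,\dots,n\}$.
\end{cor}

Call an automorphic form on $X$ a \emph{tempered eigenform} if, at every prime, it is an eigenfunction of the Hecke algebra with unitary Satake parameter. Each $E(\cdot,u,i\nu)$ is a tempered eigenform. We deduce Theorem \ref{main} from a bound in the cusp (Proposition \ref{decay}) and the following rigidity statement.

\begin{thm}\label{rigid}
Let $\mu$ be a finite $A$-invariant measure on $X$ which is a weak-$*$ limit of measures $|\phi_i|^2dx$, where the $\phi_i$ are tempered eigenforms. Then $\mu$ is a multiple of the Haar measure.
\end{thm}

The same two results apply to cusp forms.

\begin{thm}\label{cusp}
Let $\phi_i$ be $L^2$-normalized cuspidal tempered eigenforms on $X$. Then every weak-$*$ limit of $|\phi_i|^2dx$ is a probability measure. If moreover the $\phi_i$ are Maass forms with spectral parameters $i\nu_i$, where $\nu_i\in\fa^*$ tends to infinity regularly, then $|\phi_i|^2dx$ converges to the Haar probability measure.
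\end{thm}

Theorem \ref{main} is unconditional, whereas in Theorem \ref{cusp} temperedness is a genuine hypothesis. We obtain no rate of convergence. We use Hecke operators at all primes, so the question of escape of mass for eigenfunctions at a single place \cite{BL,ST} remains open.

The proof has three new ingredients. The first is the bound in the cusp. As in \cite{Sound}, it uses many primes to make a qualitative decay uniform, but Fourier coefficients are replaced by an argument about commuting projections. The second is a proof that limit measures do not charge the orbits of any proper reductive subgroup. The amplification method of Shem-Tov and Silberman \cite{STS} gives this for subgroups that are small in a suitable sense. The third is a version of the microlocal lift of \cite{SV2} which allows $\nu/|\nu|$ to approach a wall. The entropy bound follows \cite{BrL,SV}, and the measure classification is that of Einsiedler and Lindenstrauss \cite{EL}. Sums over bases of roots like $\V(\nu)$ are familiar from Arthur's work on the trace formula \cite{Ar82}.

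\section{Background on Hecke operators and Eisenstein series}
\paragraph{Notation.}
Implied constants depend only on $\G$ unless we say otherwise. Weak-$*$ limits are taken against $C_c(X)$. Let $\Delta$ be the set of simple roots, $\varpi_\alpha$ the fundamental weights, $\rho^\vee$ half the sum of the positive coroots, $W$ the Weyl group, and $D=|W|$. We regard cocharacters of $\mathbf T$ as elements of $\fa$, and use the Killing form as an inner product on $\fa$ and $\fa^*$. For $\alpha\in\Delta$ let $P_\alpha$ be the standard maximal parabolic subgroup whose unipotent radical $N_\alpha$ contains the root group of $\alpha$. Put $\Gamma_\alpha=\Gamma\cap P_\alpha$, and let $\phi_\alpha$ be the constant term of $\phi$ along $P_\alpha$.

We normalize $dH$ so that the coroot lattice has covolume $1$, and $dx$ so that
$$
\int_X\sum_{\gamma\in\mathbf B(\Z)\backslash\Gamma}F(H(\gamma x))\,dx=\int_\fa F(H)e^{-2\rho(H)}dH .
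$$
By Langlands' computation \cite{La}, $\vol(X)$ is the reciprocal of the iterated residue of $E(g,\lambda)$ at $\lambda=\rho$, that is,
\begin{equation}\label{volume}
\vol(X)=\xi(d_1)\cdots\xi(d_r).
\end{equation}

\subsection{A Hecke relation}
Let $G_p=\G(\Q_p)$, $K_p=\G(\Z_p)$ and $\tilde X_p=\G(\Z[\frac1p])\backslash G\times G_p$, so that $X=\tilde X_p/K_p$. We view functions and measures on $X$ as $K_p$-invariant objects on $\tilde X_p$. Let $I^+,I^-\subset K_p$ be the Iwahori subgroups attached to $\mathbf B$ and to its opposite. Compact groups carry their Haar probability measure. Temperedness will be used only through the next lemma.

\begin{lem}\label{hecke}
Let $\phi$ be a tempered eigenform, $z$ a dominant cocharacter, and $I\in\{I^+,I^-\}$. There are numbers $c_j$ with $|c_j|\le2^D$ such that for all $x\in\tilde X_p$,
$$
\phi(x)=\sum_{j=1}^Dc_j\,p^{j\rho(z)}\int_I\phi(xk\,z(p)^j)\,dk .
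$$
\end{lem}

\begin{proof}
We use Bernstein's presentation of the Iwahori--Hecke algebra (see \cite{HKP}). Let $I=I^+$ and let $e_I$ be its idempotent. The element $p^{j\rho(z)}e_I\,z(p)^je_I$ is the Bernstein element $\Theta_{jz}=\Theta_z^j$. The polynomial $\prod_{w\in W}(T-\Theta_{wz})$ vanishes at $T=\Theta_z$. Its coefficients are central, and act on $K_p$-fixed vectors through the Satake isomorphism. Hence $Q(\Theta_z)\phi=0$ for a monic complex polynomial $Q$ of degree $D$ with all its roots on the unit circle. Dividing by $Q(0)$ gives the claim.

The map $g\mapsto g^{-1}$ preserves the center of the algebra and the set of unitary Satake parameters. So the same relation holds for $I^+$ and antidominant $z$. Conjugating by the long Weyl element gives the case of $I^-$.
\end{proof}

\subsection{Reduction theory and truncation}
For $\alpha\in\Delta$ put $h_\alpha(g)=\varpi_\alpha(H(g))/\varpi_\alpha(\rho^\vee)$. This function is left invariant under $\Gamma_\alpha$ and $N$. Define
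$$
\hgt(g)=\max_{\alpha\in\Delta,\ \gamma\in\Gamma}h_\alpha(\gamma g),\qquad X_\tau=\{x\in X:\hgt(x)\le\tau\}.
$$
The maximum exists because, for a dominant weight $\omega$, the numbers $e^{-\omega(H(\gamma g))}$ are lengths of vectors in a lattice. The $X_\tau$ are compact and exhaust $X$. Let
$$
\Sg=\{g\in G:\beta(H(g))\ge-1\text{ for all }\beta\in\Delta\},
$$
so that $G=\Gamma\Sg$.

\begin{lem}\label{red}
There is a constant $\tau_0$ with the following properties.
\begin{enumerate}
\item If $\gamma\in\Gamma$, both $g$ and $\gamma g$ lie in $\Sg$, and $\alpha(H(g))\ge\tau_0$, then $\gamma\in\Gamma_\alpha$.
\item If $h_\alpha(g)=\max_\beta h_\beta(g)$ then $\alpha(H(g))\ge h_\alpha(g)$.
\item If $g\in\Sg$ and $h_\alpha(\gamma g)=\hgt(g)\ge\tau_0$ for some $\gamma\in\Gamma$, then $h_\alpha(g)=\hgt(g)$.
\end{enumerate}
In particular, for $\tau\ge\tau_0$ and $g\in\Sg$, we have $\Gamma g\in X_\tau$ if and only if $h_\beta(g)\le\tau$ for all $\beta$.
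\end{lem}

\begin{proof}
The first item is a standard property of Siegel sets (\cite[\S12]{Bo}, \cite[\S6]{Ar78}). In the second, $H(g)=h_\alpha(g)\rho^\vee-\sum_{\beta\ne\alpha}b_\beta\beta^\vee$ with $b_\beta\ge0$, and $\alpha(\beta^\vee)\le0$ for $\beta\neq\alpha$.

For the third, choose among the $\gamma$ in question one that maximizes $\rho(H(\gamma g))$. If $\beta(H(\gamma g))<-1$, an element of the copy of $\SL_2(\Z)$ attached to $\beta$ would add a positive multiple of $\beta^\vee$ to $H(\gamma g)$, which is impossible. So $\gamma g\in\Sg$. The first two items, applied to $\gamma g$, give $\gamma\in\Gamma_\alpha$.
\end{proof}

Let $\Lambda^\tau$ be Arthur's truncation operator with parameter $\tau\rho^\vee$. We enlarge $\tau_0$ when necessary.

\begin{thm}[{\bf Arthur} {\cite[\S1]{Ar80}}]\label{trunc}
Let $\phi$ be an automorphic form and $\tau'\ge\tau\ge\tau_0$.
\begin{enumerate}
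\item $\Lambda^\tau\phi$ is rapidly decreasing, and equals $\phi$ on $X_\tau$.
\item $(\Lambda^\tau\phi)_\alpha(g)=0$ whenever $h_\alpha(g)>\tau$.
\item $\langle\Lambda^\tau\phi,\Lambda^{\tau'}\phi\rangle=\|\Lambda^\tau\phi\|^2$.
\item For fixed $\phi$, we have $\int_{X\setminus X_\tau}|\Lambda^\tau\phi|^2\to0$ as $\tau\to\infty$.
\end{enumerate}
\end{thm}

The third item follows from the second: by unfolding, $\Lambda^\tau\phi$ is orthogonal to $\phi-\Lambda^{\tau'}\phi$ and to $\phi-\Lambda^\tau\phi$. The fourth comes from the expansion used in the proof of \cite[Lemma 1.4]{Ar80}. One term of it is $1_{X_\tau}\phi$, and the others decrease rapidly both in the height and in $\tau$. See also \cite[\S4.3]{LW}.

\subsection{Eisenstein series}
We refer to \cite{MW} for the general theory. The series $E(\cdot,u,\lambda)$ is holomorphic wherever the intertwining operators $\mathcal M(s,\lambda)$, $s\in W$, are. These operators satisfy $\mathcal M(sw,\lambda)=\mathcal M(s,w\lambda)\mathcal M(w,\lambda)$, and factor as
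$$
\mathcal M(s,\lambda)=\mathcal N(s,\lambda)\prod_{\alpha>0,\ s\alpha<0}c(\lambda(\alpha^\vee)),\qquad c(y)=\frac{\xi(1-y)}{\xi(1+y)} .
$$
Here $\mathcal N(s,\lambda)$ fixes the constant function. It is a product of rank one operators, each diagonal in an orthogonal basis of $\F$ independent of $\lambda$, with eigenvalues of the form $\pm\prod_{j=1}^k\frac{2j-1-y}{2j-1+y}$, where $y=\lambda(\alpha^\vee)$. So on a fixed $K$-type it is holomorphic and bounded in a strip around $i\fa^*$.

Put
$$
\ell(t)=-\frac{c'}c(it)=2\,\mathrm{Re}\,\frac{\xi'}\xi(1+it).
$$
This is a continuous function on $\R$. By Stirling's formula and the classical bounds for $\zeta'/\zeta$ \cite[Theorems 3.11 and 5.17]{Ti},
\begin{equation}\label{ell}
\ell(t)\sim\log|t|\qquad(|t|\to\infty),
\end{equation}
and for large $|t|$ the function $c$ is holomorphic and bounded on a disc of radius $\gg1/\log|t|$ around $it$.

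\begin{thm}[{\bf Langlands' inner product formula} {\cite[\S4]{Ar80}}]\label{MS}
Let $\theta(\lambda)=\prod_{\alpha\in\Delta}\lambda(\alpha^\vee)$. For $\tau\ge\tau_0$ and $\lambda'\in i\fa^*$ we have, as meromorphic functions of $\lambda$,
$$
\langle\Lambda^\tau E(\cdot,u,\lambda),\Lambda^\tau E(\cdot,u,\lambda')\rangle=
\sum_{s,s'\in W}\frac{e^{\tau(s\lambda-s'\lambda')(\rho^\vee)}}{\theta(s\lambda-s'\lambda')}
\langle\mathcal M(s,\lambda)u,\mathcal M(s',\lambda')u\rangle .
$$
\end{thm}

\section{The decay lemma}
\subsection{Statement of result}
Theorem \ref{MS} computes the norm of a truncated Eisenstein series, but does not say where its mass lies. In this section we show that little of it lies high in the cusp, uniformly in all spectral parameters.

\begin{prop}\label{decay}
There are constants $\delta,\tau_1>0$, depending only on $\G$, such that for every tempered eigenform $\phi$ and every $\tau\ge\tau_1$,
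$$
\int_{X\setminus X_\tau}|\Lambda^\tau\phi|^2\ll\sum_{j\ge1}e^{-\delta(\tau+j)}\int_{X_{\tau+j}}|\phi|^2 .
$$
\end{prop}

\subsection{A Hilbert space lemma}
\begin{lem}\label{hilbert}
Let $\mathcal H$ be a Hilbert space. For each prime $p$ let $U_p$ be a contraction on $\mathcal H$ which commutes with $U_q$ and $U_q^*$ for all $q\ne p$. Let $\varphi:\R\to\mathcal H$ be continuous, with $\int_0^\infty e^s\|\varphi(s)\|^2ds<\infty$. Suppose that for every $p$ there are numbers $|c_j(p)|\le2^D$ such that
\begin{equation}\label{rec}
\varphi(s)=\sum_{j=1}^Dc_j(p)\,U_p^j\varphi(s-j\log p)\qquad(s\in\R).
\end{equation}
Then there are $\eta_0,C>0$, depending only on $D$, such that
$$
\int_0^\infty e^{\eta_0s}\|\varphi(s)\|^2ds\le C\int_0^C\|\varphi(s)\|^2ds .
$$
\end{lem}

\begin{proof}
Normalize $\int_0^\infty\|\varphi\|^2=1$. Let $\eta_0=1/(8D)$, and for $0\le\eta\le\eta_0$ put
$$
Z=Z(\eta)=\int_0^\infty e^{2\eta s}\|\varphi(s)\|^2ds,\qquad\psi(s)=Z^{-1/2}e^{\eta s}\varphi(s)1_{s>0}.
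$$
Thus $\psi$ is a unit vector in $L^2(\R,\mathcal H)$. We claim that there is $\kappa>0$ such that, whenever $Z$ exceeds a constant $Z_0$,
\begin{equation}\label{window}
\int_{s_0}^{s_0+1}\|\psi(s)\|^2ds\ll Z^{-\kappa}\qquad\text{for all }s_0 .
\end{equation}

Assume this for the moment. It gives $Z'/Z=2\int s\|\psi(s)\|^2ds\gg Z^\kappa$, after increasing $Z_0$. So if $Z(\eta_0/2)\ge Z_0$, then the derivative of $Z^{-\kappa}$ on $[\eta_0/2,\eta_0]$ is at most a negative constant. Since $Z^{-\kappa}$ stays positive, we get $Z(\eta_0/2)^{-\kappa}\gg1$. In either case $Z(\eta_0/2)\le C_1$ for a constant $C_1$. At most half of $\int_0^\infty\|\varphi\|^2$ can then come from the range $e^{\eta_0s}\ge2C_1$, and the lemma follows.

We now prove \eqref{window}. Put $Y=Z^{1/8}$, and let $p$ run over the primes in $[Y,2Y]$. On $L^2(\R,\mathcal H)$ define
$$
(S_pv)(s)=U_pv(s-\log p),\qquad B_p=1-\sum_{j=1}^Dc_j(p)p^{j\eta}S_p^j .
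$$
Then $\|B_p\|\ll Y^{1/8}$. By \eqref{rec}, $B_p\psi$ vanishes outside $[0,D\log p]$, and therefore $\|B_p\psi\|\ll p^{D\eta}Z^{-1/2}\ll Y^{-3}$. Let $P_p$ be the spectral projection of $B_p^*B_p$ for the interval $[0,Y^{-2}]$. Then $\|(1-P_p)\psi\|\ll Y^{-2}$. The $P_p$ commute, so $P=\prod_pP_p$ is a projection, and
\begin{equation}\label{near}
\|(1-P)\psi\|\ll Y^{-1}.
\end{equation}

Let $e_t$ be multiplication by $e^{its}$, and write $T(t)=e_tTe_{-t}$ for an operator $T$. Since $S_p(t)=p^{it}S_p$, the operator $B_p(t)$ is a polynomial of degree at most $D$ in $p^{it}$ with constant term $1$. Also $P_p(t)$ commutes with $P_q(t')$ for $p\ne q$.

Let $\Delta_Y=Y^{-1/(8D)}$. Say that $p$ \emph{separates} the numbers $t_0,\dots,t_D$ if $|p^{it_a}-p^{it_b}|\ge\Delta_Y$ for all $a\ne b$. In that case Lagrange interpolation gives
\begin{equation}\label{lagrange}
1=\sum_{a=0}^Dl_aB_p(t_a),\qquad|l_a|\le\Delta_Y^{-D}=Y^{1/8}.
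\end{equation}
Let $v=v_{-1}$ be a unit vector, put $v_a=P_p(t_a)v_{a-1}$, and write $\|v_D\|^2=1-\epsilon$. Then $\sum_a\|v_a-v_{a-1}\|^2=\epsilon$, so $\|v-v_a\|\ll\sqrt\epsilon$. Also $\|B_p(t_a)v_a\|\le Y^{-1}$. Applying \eqref{lagrange} to $v$ we get
$$
1\ll Y^{1/8}\big(Y^{-1}+Y^{1/8}\sqrt\epsilon\big),
$$
and so $\epsilon\gg Y^{-1/2}$. Now
$$
P(t_D)\cdots P(t_0)=\prod_pP_p(t_D)\cdots P_p(t_0).
$$
If at least half of our primes separate $t_0,\dots,t_D$, this operator has norm at most $\exp(-c'Y^{1/2}/\log Y)$ for some $c'>0$.

Choose $t_0,\dots,t_D$ independently and uniformly in $[0,1]$. A given prime fails to separate them with probability $O(\Delta_Y)$. By Markov's inequality, the probability that more than half of the primes fail is also $O(\Delta_Y)$. Hence the positive operator $\bar P=\int_0^1P(t)\,dt$ satisfies
$$
\|\bar P\|^{D+1}=\|\bar P^{D+1}\|\ll\Delta_Y .
$$

Finally let $f(s)=\int_0^1e^{it(s-s_0)}dt$, so that $|f|\le1$, and $|f|\ge\frac12$ on $[s_0,s_0+1]$. For any unit vector $v$,
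$$
|\langle fP\psi,v\rangle|\le\int_0^1|\langle e_t\psi,P(t)v\rangle|\,dt\le\Big(\int_0^1\|P(t)v\|^2dt\Big)^{1/2}\le\|\bar P\|^{1/2}.
$$
Together with \eqref{near} this proves \eqref{window}.
\end{proof}

\subsection{Decay along rays}
For $\alpha\in\Delta$ fix a cocharacter $z=z_\alpha$ with $\alpha(z)>0$ and $\beta(z)=0$ for the other simple roots. For $g\in G$ put
$$
m_g(s)=e^{-2s\rho(z)}\int_{\mathbf N_\alpha(\Z)\backslash N_\alpha}|(\phi-\phi_\alpha)(n\exp(sz)g)|^2dn .
$$

\begin{lem}\label{ray}
For every tempered eigenform $\phi$, every $g\in G$ and every $s_0\in\R$,
$$
\int_{s_0}^\infty e^{\eta_0(s-s_0)}m_g(s)\,ds\le C\int_{s_0}^{s_0+C}m_g(s)\,ds .
$$
\end{lem}

\begin{proof}
We may assume $s_0=0$. Identify $\mathbf N_\alpha(\Z)\backslash N_\alpha$ with $\mathbf N_\alpha(\Q)\backslash\mathbf N_\alpha(\Ad)/\mathbf N_\alpha(\hat\Z)$, and let $\mathcal H$ be its $L^2$-space. The map $n\mapsto z(p)^{-1}nz(p)$, with $z(p)\in\mathbf T(\Q)$ embedded diagonally, induces a unitary operator $C_p$ on $L^2(\mathbf N_\alpha(\Q)\backslash\mathbf N_\alpha(\Ad))$. Let $E_p$ be the averaging over $\mathbf N_\alpha(\Z_p)$, and let $U_p$ be the restriction of $E_pC_p$ to $\mathcal H$. Then $U_p^j=E_pC_p^j$. Since $E_p$ and $C_p$ commute with $E_q$ and $C_q$ for $q\ne p$, the $U_p$ satisfy the hypothesis of Lemma \ref{hilbert}. Put
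$$
\varphi(s)(n)=e^{-s\rho(z)}(\phi-\phi_\alpha)(n\exp(sz)g).
$$

Apply Lemma \ref{hecke} with $I=I^+$. By the Iwahori factorization, the integral over $I^+$ may be replaced by one over $\mathbf N_\alpha(\Z_p)$. The relation also holds for $\phi_\alpha$, which is an average of left translates of $\phi$, and hence for $\phi-\phi_\alpha$. Multiplying the argument of the $j$-th term on the left by $z(p)^{-j}\in\mathbf T(\Q)$ turns the relation into \eqref{rec}. Finally, $\varphi(s)$ decays faster than any exponential as $s\to\infty$, since $\phi$ is an automorphic form \cite[\S I.2]{MW}. So Lemma \ref{hilbert} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Put
$$
R(\tau)=\int_{X\setminus X_\tau}|\Lambda^\tau\phi|^2=\|\Lambda^\tau\phi\|^2-\int_{X_\tau}|\phi|^2 .
$$
By Theorem \ref{trunc}(4), $R(\tau)\to0$. So it suffices to prove that for large $\tau$,
\begin{equation}\label{step}
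R(\tau)-R(\tau+1)\ll e^{-\delta\tau}\int_{X_{\tau+1}}|\phi|^2 .
\end{equation}

Let $\Omega_\alpha$ be the image in $\Gamma_\alpha\backslash G$ of
$$
\{g\in\Sg:\ \tau<h_\alpha(g)=\max_\beta h_\beta(g)\le\tau+1\}.
$$
It is a union of fibers of $\Gamma_\alpha\backslash G\to\Gamma_\alpha N_\alpha\backslash G$. By Lemma \ref{red} each $\Omega_\alpha$ embeds in $X$, and up to a null set $X_{\tau+1}\setminus X_\tau$ is their disjoint union. On $\Omega_\alpha$ the constant term of $\phi-\Lambda^\tau\phi$ is $\phi_\alpha$. So Theorem \ref{trunc} gives
\begin{align*}
\|\Lambda^{\tau+1}\phi\|^2-\|\Lambda^\tau\phi\|^2&=\|\Lambda^{\tau+1}\phi-\Lambda^\tau\phi\|^2
\ge\sum_\alpha\int_{\Omega_\alpha}|\phi-\Lambda^\tau\phi|^2\\
&\ge\sum_\alpha\int_{\Omega_\alpha}|\phi_\alpha|^2
=\int_{X_{\tau+1}\setminus X_\tau}|\phi|^2-\sum_\alpha\int_{\Omega_\alpha}|\phi-\phi_\alpha|^2 .
\end{align*}
Therefore
\begin{equation}\label{shell}
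R(\tau)-R(\tau+1)\le\sum_\alpha\int_{\Omega_\alpha}|\phi-\phi_\alpha|^2 .
\end{equation}

Let $\Omega_\alpha'$ be the image in $\Gamma_\alpha\backslash G$ of
$$
\{g\in\Sg:\ \alpha(H(g))\ge\tau/2,\ \max_\beta h_\beta(g)\le\tau+1\}.
$$
By Lemma \ref{red} it embeds in $X_{\tau+1}$. The space $\Gamma_\alpha N_\alpha\backslash G$ is a union of lines $s\mapsto\exp(sz)g$, along which its measure is $e^{-2s\rho(z)}ds$. Suppose that such a line meets the image of $\Omega_\alpha$ at $s=s_1$. Then it does so only for $s=s_1+O(1)$. At $s_1$ we have $\alpha(H)\ge\tau$, by Lemma \ref{red}(2). Decreasing $s$ does not change $\beta(H)$ for $\beta\ne\alpha$, and does not increase any $h_\beta$. So the segment $s_0\le s\le s_1$, where $s_0=s_1-\tau/(2\alpha(z))$, lies in the image of $\Omega'_\alpha$. For large $\tau$ it contains $[s_0,s_0+C]$. Applying Lemma \ref{ray} on each line and integrating over the lines, we get
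$$
\int_{\Omega_\alpha}|\phi-\phi_\alpha|^2\ll e^{-\delta\tau}\int_{\Omega'_\alpha}|\phi-\phi_\alpha|^2\le e^{-\delta\tau}\int_{\Omega_\alpha'}|\phi|^2\le e^{-\delta\tau}\int_{X_{\tau+1}}|\phi|^2,
$$
with $\delta=\min_\alpha\eta_0/(2\alpha(z_\alpha))$. With \eqref{shell} this proves \eqref{step}.
\end{proof}

\section{Proof of Theorem \ref{rigid}}
In this section $\mu$ is a probability measure on $X$ which is a weak-$*$ limit of measures $|\phi_i|^2dx$, with $\phi_i$ tempered eigenforms. The constants in Lemma \ref{hecke} are uniformly bounded. So the inequalities for $|\phi_i|^2$ that follow from it by Cauchy--Schwarz pass to $\mu$. We work with $\mu$ throughout, and it does not matter that the $\phi_i$ may have infinite norm. We will verify the hypotheses of the following theorem.

\begin{thm}[{\bf Einsiedler--Lindenstrauss} \cite{EL}, as stated in {\cite[\S2.2]{Lin2}}]\label{EL}
Let $\sigma$ be a $\mathbf T(\R)$-invariant and ergodic probability measure on $X$. Suppose that some $a\in A$ acts with positive entropy, and that $\sigma(\Gamma\mathbf L(\R)g)=0$ for every proper reductive $\Q$-subgroup $\mathbf L<\G$ and every $g\in G$. Then $\sigma$ is the Haar measure.
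\end{thm}

\subsection{Positive entropy}
Fix a closed embedding $\G\subset\SL_m$ over $\Z$. The \emph{denominator} of $\gamma\in\G(\Q)$ is the least common denominator of its entries. Fix compact sets $\Omega\subset G$ and $A_0\subset A$, and let $B_\epsilon$ be the $\epsilon$-neighborhood of $A_0$ in $G$. In this subsection constants may depend on $\Omega$ and $A_0$.

\begin{lem}[{\bf Silberman--Venkatesh} {\cite[Lemma 4.4]{SV}}]\label{SV}
There are $b,b'>0$ such that if $g\in\Omega$ and $\epsilon Q^b\le b'$, then the elements of $\G(\Q)\cap gB_\epsilon B_\epsilon^{-1}g^{-1}$ with denominator at most $Q$ lie in a single $\Q$-torus.
\end{lem}

\begin{lem}\label{tubes}
There is $\kappa>0$ such that $\mu(\Gamma gB_\epsilon)\ll\epsilon^\kappa$ for all $g\in\Omega$ and $0<\epsilon<1$.
\end{lem}

\begin{proof}
Lift $\mu$ to a $\Gamma$-invariant measure on $G$, and put $B=gB_\epsilon$. Lemma \ref{hecke}, with $I=I^+$ and $z=2\rho^\vee$, reads $\phi(x)=\sum_{\gamma\in\Sigma_p}c_\gamma\phi(\gamma x)$ for $x\in G$. Here $\Sigma_p\subset\G(\Z[\frac1p])$ consists of the elements $z(p)^{-j}n$, where $1\le j\le D$ and $n$ runs over representatives for $z(p)^j\mathbf N(\Z)z(p)^{-j}\backslash\mathbf N(\Z)$. They have denominator $p^{O(1)}$ and lie in distinct cosets $K_p\gamma$. The coefficients $c_\gamma=c_jp^{-j\rho(z)}$ satisfy $\sum|c_\gamma|^2\ll1$ and $|c_\gamma|^2\ll1/p$. Hence for any subset $\Sigma_p'\subset\Sigma_p$,
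\begin{equation}\label{spread}
\mu(B)\ll\sum_{\gamma\in\Sigma_p\setminus\Sigma'_p}\mu(\gamma B)+\frac{|\Sigma_p'|}p\sum_{\gamma\in\Sigma'_p}\mu(\gamma B).
\end{equation}

Let $Y=\epsilon^{-2\kappa}$ with $\kappa$ small, and consider the primes $p\in[Y,2Y]$. Let $\mathcal R$ be the set of $\omega\in\G(\Q)\cap BB^{-1}$ with denominator at most $Y^{C_2}$, where the constant $C_2$ is large enough that this bound holds on all the sets $\Sigma_{p'}^{-1}\Gamma\Sigma_p$. By Lemma \ref{SV}, the $\Q$-algebra $\mathcal A\subset M_m(\Q)$ generated by $\mathcal R$ is commutative and semisimple. It has a basis consisting of products of boundedly many elements of $\mathcal R$. So it has a basis of integer matrices with entries $Y^{O(1)}$, and the order $\mathcal O=\mathcal A\cap M_m(\Z)$ has discriminant $Y^{O(1)}$.

Discard the $O(1)$ primes in $[Y,2Y]$ that divide this discriminant. For the remaining primes $\mathcal O_p$ is the maximal order of $\mathcal A_p$. The elements of $\mathcal R$ have bounded valuations, so they lie in $O(1)$ classes of $\mathcal A_p^\times/\mathcal O_p^\times$, and hence in $O(1)$ cosets $K_p\omega$. This has two consequences.
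\begin{enumerate}
\item The set $\Sigma_p'=\Sigma_p\cap K_p\mathcal R$ has $O(1)$ elements.
\item The set $\mathcal R\cap\G(\Z[\frac1p])$ has $O(1)$ elements. Indeed, two of its elements in the same coset differ by an element of $\Gamma$ lying in a fixed compact set.
\end{enumerate}

Suppose that $\Gamma\gamma x=\Gamma\gamma'x'$ with $x,x'\in B$, $\gamma\in\Sigma_p$ and $\gamma'\in\Sigma_{p'}$. Then $\omega=x'x^{-1}$ lies in $\gamma'^{-1}\Gamma\gamma$, and so in $\mathcal R$. If $p'\ne p$ then $K_p\omega=K_p\gamma$, so $\gamma\in\Sigma'_p$. If $p'=p$ then there are $O(1)$ choices for $\omega$, and given $(\gamma,x)$ each of them determines $(\gamma',x')$. It follows that $\mu(\gamma B)\ll1$ for each $\gamma\in\Sigma_p$, and that
$$
\sum_p\sum_{\gamma\in\Sigma_p\setminus\Sigma_p'}\mu(\gamma B)\ll1 .
$$
Summing \eqref{spread} over $p$ gives $\mu(B)\ll Y^{-1}\log Y\ll\epsilon^\kappa$.
\end{proof}

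Suppose that $\mu$ is $A$-invariant, and let $a\in A$ be regular. A two-sided Bowen ball of length $n$ for $a$ lies in a translate of $B_\epsilon$ with $\epsilon$ exponentially small in $n$. So Lemma \ref{tubes} and the Shannon--McMillan--Breiman theorem show that $a$ has positive entropy on almost every ergodic component of $\mu$. This deduction is standard; it is written out in \cite[Lemmas 4.3, 4.4 and Proposition A.4]{ST}, and the proofs there apply to any $\G$.

\subsection{Closed orbits}
\begin{lem}\label{orbits}
Let $V$ be a non-trivial irreducible representation of $\G$ over $\Q$, and let $0\ne v_\infty\in V_\R$. Then $\mu(\{\Gamma g:gv_\infty\in V_\Q\})=0$.
\end{lem}

\begin{proof}
Fix an admissible lattice $V_\Z$. For a positive rational $q$ let $O_q$ be the set of $\Gamma g$ such that $q\,gv_\infty$ is a primitive vector of $V_\Z$. These sets are disjoint. After rescaling $v_\infty$, it suffices to show that $\mu(O_1)=0$.

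Let $\omega$ be the highest weight of $V$, and $\mathbf P$ the stabilizer of the highest weight line. Choose a dominant cocharacter $z$ which is killed by exactly those simple roots that are orthogonal to $\omega$. Then $\omega(z)>0$, and $\omega'(z)<\omega(z)$ for all other weights $\omega'$ of $V$. We will show that for all large primes $p$,
\begin{equation}\label{goal}
\mu(O_1)\ll\sum_{j=1}^D\mu(O_{p^{j\omega(z)}}).
\end{equation}
Since the sets on the right are disjoint as $p$ varies, this proves the lemma.

For $x=(g,g_p)\in\tilde X_p$ with $gv_\infty\in V_\Q$, put $v(x)=g_p^{-1}gv_\infty\in V_{\Q_p}$. This is well defined, and $v(xh)=h^{-1}v(x)$ for $h\in G_p$. If $x$ lies over $O_1$ then $xh$ lies over $O_q$, where $q=\|v(xh)\|_p$.

Let $S$ be the set of $x$ over $O_1$ for which the highest weight coordinate of $v(x)$ is a unit. It is right $I^-$-invariant. For large $p$, the reduction of $V$ is absolutely irreducible. So for a non-zero vector $\bar v$ modulo $p$, the highest weight coordinate of $k^{-1}\bar v$ is a non-zero regular function of $k$ of bounded degree, and it vanishes on a proportion $O(1/p)$ of $\G(\mathbb F_p)$. Hence $\mu(S)\ge\frac12\mu(O_1)$. Write $z_j=z(p)^j$. Lemma \ref{hecke} with $I=I^-$ gives
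\begin{equation}\label{cone}
\mu(S)\ll\sum_{j=1}^Dp^{2j\rho(z)}\mu(Sz_j).
\end{equation}

Let $x\in S$. The vector $p^{j\omega(z)}v(xz_j)$ is integral, and it reduces to a non-zero highest weight vector modulo $p$. In particular $Sz_j$ lies over $O_{p^{j\omega(z)}}$. We claim that
\begin{equation}\label{unique}
x,x'\in S,\quad k\in K_p,\quad xz_jk=x'z_j\quad\Longrightarrow\quad k\in z_j^{-1}K_pz_j .
\end{equation}
Indeed, such a $k$ fixes the highest weight line modulo $p$. So $k^{-1}=\bar nb$, where $b\in\mathbf P(\Z_p)$ and $\bar n$ lies in the unipotent radical $\bar{\mathbf U}$ of the opposite parabolic. Put $\bar n'=z_j\bar nz_j^{-1}$ and $b'=z_jbz_j^{-1}$, so that $v(x')=\bar n'b'v(x)$. The element $b'$ lies in $\mathbf P(\Z_p)$, and its unipotent part is trivial modulo $p$. Hence $v'=b'v(x)$ is integral, and its highest weight component $v'_\omega$ is primitive.

Write $\bar n'=\exp(\sum_{l\ge1}Y_l)$, where $Y_l$ has degree $-l$ in the grading defined by $z$. The component of $\bar n'v'$ of degree $\omega(z)-l$ is $Y_lv'_\omega$ plus a polynomial in $v',Y_1,\dots,Y_{l-1}$, with $p$-integral coefficients. For large $p$ the map $Y\mapsto Yv'_\omega$ is injective on $\mathrm{Lie}\,\bar{\mathbf U}$ modulo $p$. Since $\bar n'v'$ is integral, it follows by induction that all the $Y_l$ are integral. So $\bar n'b'\in K_p$, which proves \eqref{unique}.

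The group $K_p\cap z_j^{-1}K_pz_j$ has index at least $p^{2j\rho(z)}$ in $K_p$. By \eqref{unique}, the set $Sz_j$ therefore occupies a proportion at most $p^{-2j\rho(z)}$ of each $K_p$-orbit. Since $\mu$ is $K_p$-invariant,
$$
\mu(Sz_j)\le p^{-2j\rho(z)}\mu(O_{p^{j\omega(z)}}).
$$
Inserting this in \eqref{cone} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We may assume that $\mu$ is a probability measure. Let $\mu'$ be the average of its translates under the finite group $M$. It is invariant under $\mathbf T(\R)=MA$. Each translate is again a limit of the kind considered above, so Lemmas \ref{tubes} and \ref{orbits} hold for $\mu'$. In particular, almost every $\mathbf T(\R)$-ergodic component $\sigma$ of $\mu'$ has positive entropy.

Suppose that $\sigma(\Gamma Lg)>0$, where $L=\mathbf L(\R)$ and $\mathbf L$ is a proper reductive $\Q$-subgroup. By invariance and Fubini's theorem, there is $g_0\in G$ such that $g_0a\in Lg$ for a set of $a\in A$ of positive measure. This forces $gAg^{-1}\subset L$. Maximal split tori of $L$ are conjugate, and $A$ has finite index in its normalizer, so this leaves finitely many cosets $Lg$ for each $\mathbf L$. Thus only countably many orbits $\Gamma Lg$ can be charged by an invariant measure.

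For each such orbit, $\G/\mathbf L$ is an affine variety of positive dimension. So $\mathbf L$ fixes a non-zero rational vector $v$ in some non-trivial irreducible representation. Lemma \ref{orbits}, with $v_\infty=g^{-1}v$, shows that $\mu'(\Gamma Lg)=0$. Hence almost every $\sigma$ satisfies the hypotheses of Theorem \ref{EL}, and $\mu'$ is the Haar measure. Finally $\mu\le|M|\mu'$, and $A$ acts ergodically with respect to the Haar measure, so $\mu=\mu'$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{The total mass}
Since the root system is irreducible, the coroots on which a non-zero functional does not vanish span $\fa$. By compactness, the coroots with $|\nu(\alpha^\vee)|\gg|\nu|$ span $\fa$. So as $\nu$ tends to infinity regularly,
\begin{equation}\label{size}
\V(\nu)\asymp(\log|\nu|)^r .
\end{equation}

\begin{lem}\label{norm}
Let $\nu$ tend to infinity regularly.
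\begin{enumerate}
\item For $u\in\F$ we have $\|\Lambda^\tau E(\cdot,u,i\nu)\|^2\ll_u(\tau+\log|\nu|)^r$, uniformly in $\tau\ge\tau_0$.
\item For fixed $\tau\ge\tau_0$ we have $\|\Lambda^\tau E(\cdot,i\nu)\|^2\sim\V(\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $L=\tau+\log|\nu|$. In Theorem \ref{MS} take $\lambda'=i\nu$ and $\lambda=i\nu+y\rho/L$, where $y$ is complex and $|y|\le y_0$ for a small constant $y_0$. The left-hand side is holomorphic in $y$. On the right, the exponentials and the inner products are $O_u(1)$. Each denominator is a product of $r$ factors $a+by/L$, where $b$ is a non-zero integer. There are boundedly many such factors, so on some circle $|y|=y_1\le y_0$ they are all $\gg1/L$. The maximum principle gives the first item.

For the second, let $u=1$, $\lambda=i\nu$ and $\lambda'=i\nu'$ with $\nu'$ generic and close to $\nu$. Fix $w\in W$, and collect the terms with $s'=sw$. Put $\zeta_w=i(\nu-w\nu')$. Let $\ell_\alpha$ be the mean value of $\ell$ between $(w\nu')(\alpha^\vee)$ and $\nu(\alpha^\vee)$, so that
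$$
c(\lambda(\alpha^\vee))\,\overline{c((w\lambda')(\alpha^\vee))}=e^{-\ell_\alpha\zeta_w(\alpha^\vee)} .
$$
We have $s^{-1}\rho^\vee=\rho^\vee-\sum_{\alpha>0,\,s\alpha<0}\alpha^\vee$. So up to a factor of modulus $1$, which equals $1$ for $w=1$, these terms add up to
\begin{equation}\label{brion}
\sum_{s\in W}\frac{e^{\zeta_w(H_s)}}{\theta(s\zeta_w)},\qquad H_s=\tau\rho^\vee-\sum_{\alpha>0,\ s\alpha<0}(\tau+\ell_\alpha)\alpha^\vee .
\end{equation}
Since $\ell$ is bounded below, we may assume $\tau+\ell_\alpha>0$. Then the $H_s$ are the vertices of the polytope
$$
\Pi_w=\tau\rho^\vee-\sum_{\alpha>0}[0,\tau+\ell_\alpha]\,\alpha^\vee,
$$
whose tangent cone at $H_s$ is spanned by the vectors $-s^{-1}\alpha^\vee$, $\alpha\in\Delta$. By the vertex formula for the Fourier transform of a polytope (see \cite[\S6]{Ar81}), the sum \eqref{brion} equals $\int_{\Pi_w}e^{\zeta_w(H)}dH$.

Now let $\nu'\to\nu$. For $w\ne1$ we have $|\nu-w\nu|\to\infty$, and the divergence theorem bounds the integral by $O(L^{r-1})$. For $w=1$ we get
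$$
\vol(\Pi_1)=\sum_F|\det F^\vee|\prod_{\alpha\in F}\big(\tau+\ell(\nu(\alpha^\vee))\big),
$$
by the formula for the volume of a sum of segments. The second item follows from \eqref{ell} and \eqref{size}.
\end{proof}

\begin{cor}\label{mass}
Let $\nu$ tend to infinity regularly. For each $u\in\F$ the functions $\V(\nu)^{-1/2}E(\cdot,u,i\nu)$ are bounded in $L^2_{\mathrm{loc}}(X)$. Every weak-$*$ limit of $\V(\nu)^{-1}|E(x,i\nu)|^2dx$ is a probability measure.
\end{cor}

\begin{proof}
The first claim follows from Lemma \ref{norm}(1) and \eqref{size}, since truncation does not change a function on $X_\tau$. Inserting the same bound in Proposition \ref{decay}, and using Lemma \ref{norm}(2), we get for each fixed large $\tau$
$$
\frac1{\V(\nu)}\int_{X_\tau}|E(x,i\nu)|^2dx=1+o(1)+O(e^{-\delta\tau/2}).
$$
This proves the second claim.
\end{proof}

\subsection{The microlocal lift}
Let $\pi_\lambda$ be the principal series action of $(\mathfrak g,K)$ on $\F$, given by right translation of the functions $u_\lambda$. In the next lemma, the construction of $\mu$ is that of Silberman and Venkatesh \cite{SV2}. Tensoring with finite-dimensional representations lets us drop their assumption that $\nu/|\nu|$ stays away from the walls.

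\begin{lem}\label{lift}
Let $\nu_n$ tend to infinity regularly. Let $\iota_n$ be $(\mathfrak g,K)$-maps from $(\pi_{i\nu_n},\F)$ to $C^\infty(X)$. Suppose that for all $u,u'\in\F$ the measures
$$
\mu_n(f;u,u')=\int_Xf\cdot\iota_nu\cdot\overline{\iota_nu'}\,dx
$$
converge weak-$*$, say to $\mu_\infty(f;u,u')$. Then there is an $A$-invariant measure $\mu$ on $X$, lying in the weak-$*$ closure of the set of measures $|\iota_nu|^2dx$, such that
\begin{equation}\label{disint}
\mu_\infty(f;u,u')=\int_Ku(k)\overline{u'(k)}\int_Xf(xk)\,d\mu(x)\,dk .
\end{equation}
\end{lem}

\begin{proof}
Passing to a subsequence, we may assume that all the $\nu_n$ lie in one Weyl chamber. Let $V$ be an irreducible finite-dimensional representation of $G$, and $\omega$ its highest weight for that chamber. Then $\langle\nu_n,\omega-\omega'\rangle\to\infty$ for every other weight $\omega'$.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $X_j$ be an orthonormal basis of $\mathfrak p$. Give $V$ a $K$-invariant inner product for which the $X_j$ are self-adjoint. Let $H_\nu\in\fa$ be dual to $\nu$. From the definition of $u_\lambda$,
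$$
\pi_{i\nu}(X_j)u(k)=i\langle\mathrm{Ad}(k^{-1})H_\nu,X_j\rangle u(k)+\pi_0(X_j)u(k).
$$
So on the space $\F\otimes V$ of $V$-valued functions,
$$
\sum_j\pi_{i\nu}(X_j)\otimes X_j=i\,\mathrm{Ad}(k^{-1})H_\nu+\mathcal D,\qquad\mathcal D=\sum_j\pi_0(X_j)\otimes X_j,
$$
and $\mathcal D$ does not depend on $\nu$. Let $P_{\omega'}(k)$ be the orthogonal projection onto $k^{-1}V_{\omega'}$. Its entries lie in $\F$. Extend $\mu_n$ to $\F\otimes V$ using the inner product of $V$. Let $w,w'\in\F\otimes V$ lie in the ranges of $P_{\omega'}$ and $P_{\omega''}$. For $f\in C_c^\infty(X)$, integration by parts gives
\begin{multline}\label{parts}
i\langle\nu_n,\omega'-\omega''\rangle\,\mu_n(f;w,w')\\
=-\mu_n(f;\mathcal Dw,w')-\mu_n(f;w,\mathcal Dw')-\sum_j\mu_n(X_jf;X_jw,w'),
\end{multline}
where in $X_jw$ the matrix $X_j$ acts on $V$. The right-hand side is bounded in $n$.

If exactly one of $\omega',\omega''$ equals $\omega$, it follows that $\mu_\infty(f;w,w')=0$. Hence $\mu_\infty(f;P_\omega w,w')=\mu_\infty(f;w,P_\omega w')$ for all $w,w'\in\F\otimes V$. In other words,
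$$
\mu_\infty(f;\sigma u,u')=\mu_\infty(f;u,\bar\sigma u')
$$
for every entry $\sigma$ of $P_\omega$. For regular $\omega$ these entries separate the points of $M\backslash K$. The unital algebra they generate is stable under $K$ and complex conjugation, so by the Stone--Weierstrass theorem it is all of $\F$. Therefore $\mu_\infty(f;u,u')=\mu_\infty(f;u\bar u',1)$.

For $K$-finite $f$, the functional $\sigma\mapsto\mu_\infty(f;\sigma,1)$ vanishes on all but finitely many $K$-types. So it is integration against some $F_f\in\F$. Define $\mu(f)=F_f(1)$. Choose unit vectors $u_l\in\F$ such that $|u_l|^2$ tends to the delta measure at the identity coset. Then $\mu(f)=\lim_l\mu_\infty(f;u_l,u_l)$. The positive measures $\mu_\infty(\cdot;u_l,u_l)$ all have the same projection to $X/K$. So they converge weak-$*$ to a measure extending $\mu$, which lies in the required closure. Formula \eqref{disint} follows from $K$-equivariance.

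It remains to prove invariance. Take $\omega'=\omega''=\omega$ in \eqref{parts}, so that the left-hand side vanishes. Put $\sigma(k)=\langle w(k),w'(k)\rangle$ and $a_j(k)=\langle\mathrm{Ad}(k^{-1})H_\omega,X_j\rangle$. Then $\langle X_jw,w'\rangle=a_j\sigma$ pointwise. The representation $\pi_0$ is the action on half-densities on $M\backslash K=MAN\backslash G$. So if $\mathcal X_j$ is the vector field defined by $X_j$ on this space, then pointwise
$$
\langle\mathcal Dw,w'\rangle+\langle w,\mathcal Dw'\rangle=\mathrm{div}\Big(\sigma\sum_ja_j\mathcal X_j\Big).
$$
This is zero, because $\sum_ja_j(k)X_j=\mathrm{Ad}(k^{-1})H_\omega$ lies in the stabilizer of the point $Mk$. In the limit, \eqref{parts} therefore becomes
$$
\int_K\sigma\sum_ja_jF_{X_jf}\,dk=0 .
$$
Since $\mathrm{tr}\,P_\omega=1$, the functions $\sigma$ obtained in this way span $\F$. So $\sum_ja_jF_{X_jf}=0$, and evaluating at $k=1$ gives $\mu(H_\omega f)=0$. As $V$ varies the vectors $H_\omega$ span $\fa$, so $\mu$ is $A$-invariant.
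\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu_n$ tend to infinity regularly, and put $\iota_nu=\V(\nu_n)^{-1/2}E(\cdot,u,i\nu_n)$. It suffices to prove the convergence along a subsequence. By Corollary \ref{mass} and a diagonal argument, we may assume that the hypothesis of Lemma \ref{lift} holds. Let $\mu$ be the resulting $A$-invariant measure. Taking $u=u'=1$ in \eqref{disint} and using Corollary \ref{mass}, we see that $\mu$ is a probability measure. Every $\iota_nu$ is a tempered eigenform, so Theorem \ref{rigid} gives $\mu=dx/\vol(X)$. Now \eqref{disint} and \eqref{volume} give the theorem.
\end{proof}

\section{Adjustments for the case of cusp forms}
\begin{proof}[Proof of Theorem \ref{cusp}]
If $\phi$ is cuspidal then $\Lambda^\tau\phi=\phi$. So for a normalized cuspidal tempered eigenform, Proposition \ref{decay} gives
$$
\int_{\hgt(x)>\tau}|\phi(x)|^2dx\ll e^{-\delta\tau},
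$$
with constants depending only on $\G$. This proves the first claim, and takes the place of Corollary \ref{mass}.

For the second claim, $\phi_n$ generates a copy of the unitary spherical principal series $\pi_{i\nu_n}$. So there is an isometric $(\mathfrak g,K)$-map $\iota_n:\F\to L^2(X)$ with $\iota_n1=\phi_n$. Since the Hecke operators commute with $G$, its image consists of tempered eigenforms. Lemma \ref{lift} and Theorem \ref{rigid} now apply exactly as in the proof of Theorem \ref{main}.
\end{proof}

\end{document}
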